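\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{fullpage}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\lev}{\operatorname{lev}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Strongly 1-Bounded Free Factors of Free Group Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a countable ICC group $G$ whose von Neumann algebra is non-amenable and strongly $1$-bounded, and satisfies $L(G)*L(\F_\infty)\cong L(\F_\infty)$. A non-amenable free factor of a free group factor therefore need not be a free group factor. As an application, we show that $L(\F_2)$ is the free product of any number $r\ge2$ of copies of one freely indecomposable factor. We also show that $L^\infty(U_n^+)$, $n\ge3$, is a free group factor exactly when a certain strongly $1$-bounded factor is a free factor of $L(\F_2)$. Our theorem shows that strong $1$-boundedness cannot rule this out, but it does not decide the question for $U_n^+$.
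\end{abstract}
\maketitle

\section{Introduction}

Write $\F_r$ for the free group of rank $r\le\infty$, and $L(\Lambda)$ for the von Neumann algebra of a discrete group $\Lambda$. Banica \cite{Ba} showed that the free unitary quantum group $U_n^+$ is the free complexification of the free orthogonal quantum group $O_n^+$, and that $L^\infty(U_2^+)\cong L(\F_2)$. In his paper on strong Haagerup inequalities, Brannan \cite[Section 6]{Br} asked whether $L^\infty(U_n^+)$ is a free group factor for every $n$, and whether the operator algebras of $U_n^+$ have the metric and Haagerup approximation properties. He later proved both approximation properties \cite{Br2}. The first question is still open. For $O_n^+$, it was answered by means of Jung's notion of strong $1$-boundedness \cite{Ju}.

\begin{thm}\cite{BrVe}\label{thm_BV}
For $n\ge3$, $L^\infty(O_n^+)$ is strongly $1$-bounded. In particular, it is not a free group factor.
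\end{thm}

As we recall in Section \ref{sec_apps}, $L^\infty(U_n^+)\cong\cQ_n*L(\Z)$, where $\cQ_n$ is the even part of $L^\infty(O_n^+)$. The factor $\cQ_n$ is also non-amenable and strongly $1$-bounded. This suggests a negative answer to Brannan's question. Every free factor of a free group is free, and the Kurosh-type theorems of \cite{Oz,IPP} recover the components of a free product of II$_1$ factors under hypotheses such as non-primeness or property (T), both of which imply strong $1$-boundedness. One is led to ask whether a non-amenable strongly $1$-bounded factor $Q$ can be a \emph{free factor} of a free group factor, meaning that $Q*Q'\cong L(\F_r)$ for some $Q'$ and $r$.

In a different direction, the isomorphism problem for the free group factors was recently solved.

\begin{thm}\cite{OA}\label{thm_OA}
The factors $L(\F_r)$, $1<r\le\infty$, are all isomorphic.
\end{thm}

Theorem \ref{thm_OA} changes the rank of a free group factor, but it does not produce a free factor of a new kind. In this paper, we show that such free factors exist. Our main result is the following.

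\begin{thm}\label{thm_main}
There is a countable, non-amenable, locally virtually free ICC group $G$ such that $L(G)$ is strongly $1$-bounded and
$$L(G)*L(\F_\infty)\cong L(\F_\infty).$$
\end{thm}

The factor $L(G)$ is not a free product of two diffuse algebras. Combining Theorems \ref{thm_OA} and \ref{thm_main}, we find that neither the components nor the length of a decomposition into such factors is an invariant.

\begin{cor}\label{cor_main}
For every $2\le r\le\infty$,
$$L(G*\Z)\cong L(\underbrace{G*\cdots*G}_{r})\cong L(\F_2).$$
Moreover, the amplifications $L(G)^t$, $t>0$, are pairwise non-isomorphic, and $L(G)^s*L(G)^t\cong L(\F_2)$ for all $s,t>0$.
\end{cor}

So the free product of $L(\Z)$ with a non-amenable strongly $1$-bounded factor can be a free group factor, and Theorem \ref{thm_BV} alone cannot settle the question for $U_n^+$. We stress that we do not settle that question for any $n\ge3$.

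The group $G$ is an increasing union of groups $G_k$. Each $G_k$ is generated by a fixed locally finite group and by letters of total free dimension at most $2^{1-k}$. The inclusion $G_k\subset G_{k+1}$ rewrites half of this dimension as long words in the other half, and we approximate it by an automorphism. For this we use the flow introduced in \cite{OA}, which is driven by a cocycle that is small on generators and has a prescribed value on a long word. See also Shlyakhtenko's subsequent work \cite{Sh1,Sh2} on Fuchsian groups and free complementation. We prove what we need about this flow, so Theorem \ref{thm_main} does not depend on Theorem \ref{thm_OA}.

The new point is quantitative. To keep the entropy finite, the logarithm of the word length may do little more than double at each step. To obtain an isomorphism in the limit, the automorphisms must not produce longer words than this allows. We achieve both by using nearly square Fox matrices, and by bounding the derivative of the flow independently of the word length. The latter bound comes from Haagerup's inequality.

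The paper is arranged as follows. Section \ref{sec_prelim} collects the known results we use. Section \ref{sec_groups} introduces the groups and the long words, and Section \ref{sec_flow} constructs the automorphisms. Theorem \ref{thm_main} is proved in Section \ref{sec_proof}. Section \ref{sec_apps} contains the proof of Corollary \ref{cor_main} and the discussion of $U_n^+$.

\section{Preliminaries and Notation}\label{sec_prelim}

All von Neumann algebras carry a faithful normal tracial state $\tau$, which is preserved by all embeddings. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the $L^2$-norm, and $\F(\Omega)$ for the free group on a set $\Omega$. We identify a group algebra with its image in the regular representation.

\subsection{Haagerup's Inequality}

If $f\in\C\F(\Omega)$ is supported on reduced words of length $d$, then $\|f\|\le(d+1)\|f\|_2$ \cite[Lemma 1.4]{Ha}. We need a version with coefficients.

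\begin{lem}\label{lem_Haagerup}
Let $\cN\rtimes H$ be a tracial crossed product and let $\mathcal P$ be a tracial von Neumann algebra. Let $W$ be a finite set of reduced words of length $d$ in a free subgroup of $H$. If $c_h\in(\cN\bar\otimes\mathcal P)(h\otimes1)$ for $h\in W$, then
$$\Big\|\sum_{h\in W}c_h\Big\|\le(d+1)|W|^{1/2}\max_h\|c_h\|.$$
\end{lem}

\begin{proof}
The space $L^2(\cN\rtimes H)\otimes L^2(\mathcal P)$ is an orthogonal sum indexed by $g\in H$, and $c_h$ maps the summand $g$ into the summand $hg$. The left side is therefore at most the norm of $\sum_h\|c_h\|\,h$ on $\ell^2(H)$. Now apply Haagerup's inequality.
\end{proof}

We also use Voiculescu's inequality \cite{Vo2,Jun}: for centered $*$-free elements $a_i$,
\begin{equation}\label{eq_Voic}
\Big\|\sum_ia_i\Big\|\le\max_i\|a_i\|+2\Big(\sum_i\|a_i\|_2^2\Big)^{1/2}.
\end{equation}

\subsection{1-Bounded Entropy}

\begin{defn}
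Let $\Lambda$ be a countable group, let $F,F'\subset\Lambda$ be finite, and let $\gamma,\epsilon>0$. An \emph{$(F',\gamma)$-microstate} is a map $\phi:\Lambda\to U(n)$ with $\|\phi(gh)-\phi(g)\phi(h)\|_2<\gamma$ and $|\mathrm{tr}\,\phi(g)-\tau(g)|<\gamma$ for all $g,h\in F'$. Let $\mathrm{Cov}_n(F,\epsilon;F',\gamma)$ be the $\epsilon$-covering number of the set of these maps for the pseudometric
$$d_F(\phi,\psi)=\inf_{v\in U(n)}\max_{g\in F}\|v\phi(g)v^*-\psi(g)\|_2 .$$
The \emph{$1$-bounded entropy} of $L(\Lambda)$ is
$$h(L(\Lambda))=\sup_{F,\epsilon}\ \inf_{F',\gamma}\ \limsup_{n\to\infty}\ n^{-2}\log\mathrm{Cov}_n(F,\epsilon;F',\gamma).$$
\end{defn}

This is a special case of Hayes' invariant $h(M)$ of a tracial von Neumann algebra \cite{Hay,HJK}. A II$_1$ factor $M$ is strongly $1$-bounded if and only if $h(M)<\infty$. A free product of two diffuse Connes embeddable algebras has $h=\infty$.

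\subsection{Free Products and Amplifications}

For II$_1$ factors $Q_1,Q_2$, Dykema and R\u adulescu \cite{DyRa} proved that
\begin{equation}\label{eq_DR}
(Q_1*L(\F_r))^t\cong Q_1^t*L(\F_{r/t^2}),\qquad (Q_1*Q_2)^{1/2}\cong Q_1^{1/2}*Q_2^{1/2}*L(\F_3).
\end{equation}
Compressing by $1/2$ and using $L(\F_3)\cong L(\F_4)\cong L(\F_\infty)$ from Theorem \ref{thm_OA}, we obtain
\begin{equation}\label{eq_absorb}
Q_1*L(\Z)\cong Q_1*L(\F_\infty),\qquad Q_1*Q_2\cong Q_1*Q_2*L(\F_\infty).
\end{equation}
These formulas are used only in Section \ref{sec_apps}.

\section{Groups and Long Words}\label{sec_groups}

\subsection{The Ambient Group}

Let $K$ be the group of finitely supported permutations of $\N$. For $k\ge2$, let $q_k$ be the power of $2$ in $[32k^2,64k^2)$. Let $K_k\subset K$ be generated by as many of the transpositions $(1\,2),(3\,4),\ldots$, in this order, as are needed to have $|K_k|=2^kq_k$. Let $X_k$ be a set of $n_k=\lfloor(1-1/k)q_k\rfloor$ \emph{letters}, and put $X=\bigsqcup_{k\ge2}X_k$. For $x\in X_k$, we write $\lev x=k$ and $K_x=K_k$. Then
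\begin{equation}\label{eq_dim}
\sum_{x\in X_k}|K_x|^{-1}\le2^{-k}.
\end{equation}
Define $R_k$ by $16k^2\le2^{R_k}<32k^2$, and put
$$Y_k=X_{k+1}\cup\cdots\cup X_{k+R_k},\qquad \nu_k=\sum_{y\in Y_k}\frac{|K_k|}{|K_y|}=q_k\sum_{r=1}^{R_k}2^{-r}\frac{n_{k+r}}{q_{k+r}}.$$
For $j>k$ we have $n_j/q_j\ge1-\frac1{k+1}-\frac1{32k^2}$. Hence $\nu_k-n_k\ge q_k\big(\frac1{k(k+1)}-\frac3{32k^2}\big)$, and so
\begin{equation}\label{eq_nu}
n_k+2\le\nu_k\le64k^2.
\end{equation}

Throughout, $P$ denotes a quantity bounded by $Ck^C$ for an absolute constant $C$. Its value may change from line to line. Thus $n_k,\nu_k,|Y_k|\le P$, and $2^{\lev x}|K_x|\le e^P$ for $x\in X_k\cup Y_k$.

For $X'\subseteq X$, define
$$\Gamma(X')=\langle K,X'\mid x\kappa=\kappa x\ \ (x\in X',\ \kappa\in K_x)\rangle=\F(\Omega(X'))\rtimes K,$$
where $\Omega(X')=\bigsqcup_{x\in X'}K/K_x$ is the set of $K$-conjugates of the letters in $X'$. Put $\Gamma=\Gamma(X)$ and $\Gamma^N=\Gamma(X_2\cup\cdots\cup X_N)$. For $g\in\Gamma$, let $|g|_x$ be the number of conjugates of $x^{\pm1}$ in the reduced word representing the $\F(\Omega(X))$-component of $g$.

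The edges of the Cayley graph of $\F(\Omega(X))$ labelled by conjugates of $x$ are indexed by $\Gamma/K_x$, and a reduced word uses no edge twice. This gives Fox's formula: every $1$-cocycle $c$ which vanishes on $K$ satisfies
\begin{equation}\label{eq_Fox}
c(g)=\sum_{x}\sum_{r=1}^{|g|_x}\pm h_{x,r}\cdot c(x).
\end{equation}
Here the signs and the elements $h_{x,r}$ depend only on $g$, and for fixed $x$ the cosets $h_{x,r}K_x$ are distinct. If $g\in\Gamma^N$, then $h_{x,r}\in\Gamma^N$.

\subsection{Derivations and Energy}

Let $M=L(\Gamma)$ and $\fM=M\bar\otimes M^{op}$. We denote the product of $\fM$ by $\#$, and make $\fM$ an $M$-bimodule by $aTb=(a\otimes b)\#T$. For each letter $x$, the projection $\omega_x=|K_x|^{-1}\sum_{\kappa\in K_x}\kappa\otimes\kappa^{-1}$ satisfies $\kappa\omega_x=\omega_x\kappa$ for $\kappa\in K_x$. So there is a derivation $\partial_x:\C\Gamma\to\fM$ with $\partial_xx=\omega_xx$ which vanishes on $K$ and on all other letters.

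By \eqref{eq_Fox}, the vectors $\partial_xg$, $g\in\Gamma$, are orthogonal, and $\|\partial_xg\|_2^2=|g|_x/|K_x|$. Hence $\partial_x$ is closable on $L^2(M)$, and we use the same symbol for its closure. The bounded elements of its domain form a $*$-algebra on which the Leibniz rule holds \cite{DaLi}. For $a=\sum_ga_gg\in M$, define the \emph{energy}
$$\cE_k(a)=\sum_{\lev x\ge k}2^{-\lev x}\|\partial_xa\|_2^2=\sum_g|a_g|^2\,\cE_k(g),\qquad \cE_k(g)=\sum_{\lev x\ge k}\frac{|g|_x}{2^{\lev x}|K_x|}.$$

Suppose that $\phi\in\mathrm{Aut}(M)$ fixes $K$ pointwise, and that $\partial_z\phi(x)\in\fM$ for a letter $z$ and all letters $x$. Then we have the chain rule
\begin{equation}\label{eq_chain}
\partial_z\phi(a)=\sum_x(\phi\otimes\phi)(\partial_xa)\,\#\,\big(\partial_z\phi(x)\,\phi(x)^*\big),\qquad(a\in\C\Gamma).
\end{equation}
Indeed, both sides are $\phi$-twisted derivations which vanish on $K$. They agree on each letter $x$ because $\partial_z\phi(x)\,\phi(x)^*$ commutes with $K_x$.

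\subsection{Long Words}\label{sec_words}

We say that elements $b_i$ commuting with $K_k$ are \emph{free of level $k$ over} $\Gamma(X')$ if the natural map $\Gamma(X')*_{K_k}(K_k\times\F(\{b_i\}))\to\Gamma$ is injective.

\begin{lem}\label{lem_spacers}
Let $s\notin X'$ be a letter of level $j>k$. There is an infinite sequence $b_i\in\Gamma(\{s\})$, with $|b_i|_s=3$, which is free of level $k$ over $\Gamma(X')$.
\end{lem}

\begin{proof}
Let $I$ be the set of points moved by $K_j$ but not by $K_k$. Choose disjoint sets $I_1,I_2,\ldots$ of the same size as $I$, outside the support of $K_j$. Let $h_i$ be an involution which exchanges $I$ and $I_i$ and fixes all other points. Then $h_i$ commutes with $K_k$, we have $K_j\cap h_iK_jh_i^{-1}=K_k$, and the double cosets $K_jh_iK_j$ are distinct.

Put $b_i=s(h_ish_i^{-1})s$. Each conjugate $\kappa b_i\kappa^{-1}$ is a positive word of length three in $\Omega(\{s\})$. Its first two letters determine the pair $(i,\kappa K_k)$, and so do its last two. In a reduced product of these conjugates and their inverses, no middle letter can therefore cancel. They form a basis of a free subgroup $\Phi$, and the group generated by $\Gamma(X')$ and the $b_i$ is $(\F(\Omega(X'))*\Phi)\rtimes K$, as required.
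\end{proof}

Now fix integers $k\ge2$, $N\ge k+R_k$ and $\ell\ge1$, and a letter $s$ of level $N'>N$. Let $y_1,\ldots,y_{\bar\ell}$ be a list in which each element of $Y_k$ occurs exactly $\ell$ times. Using Lemma \ref{lem_spacers}, choose elements $b_{x,r}$, for $x\in X_k$ and $1\le r\le\bar\ell+1$, which are free of level $k$ over $\Gamma^N$. Put
$$g_{x,r}=b_{x,1}y_1b_{x,2}\cdots y_{r-1}b_{x,r},\qquad w_x=g_{x,\bar\ell+1}.$$
Since $b_{x,r}=y_{r-1}^{-1}g_{x,r-1}^{-1}g_{x,r}$ for $r\ge2$, the $g_{x,r}$ are also free of level $k$ over $\Gamma^N$. In particular, there is an injective homomorphism
$$\iota:\Gamma^N\to\Gamma^{N'},\qquad\iota(x)=w_x\quad(x\in X_k),$$
which fixes $K$ and all other letters. We extend it to $L(\Gamma^N)$.

\section{Approximation by Automorphisms}\label{sec_flow}

This section is devoted to the following estimate. The essential point is the exact power of $\ell$ in (ii) and (iii).

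\begin{prop}\label{prop_step}
There are integers $B_k\le e^P$ with the following property. Given $k$, $N$ and $\ell$ as above, if $N'$ is large enough, then there is $\theta\in\mathrm{Aut}(M)$ such that:
\begin{enumerate}
\item[(i)] $\theta(L(\Gamma^j))=L(\Gamma^j)$ for all $j\ge N'$;
\item[(ii)] $\|\theta(a)-\iota(a)\|_2^2\le B_k\ell^{-1}\cE_k(a)$ for all $a\in L(\Gamma^N)$;
\item[(iii)] $\cE_{k+1}(\theta(a))$ and $\cE_{k+1}(\iota(a))$ are at most $B_k\ell\,\cE_k(a)$ for all $a\in L(\Gamma^N)$.
\end{enumerate}
\end{prop}

We write $m=n_k$, $\nu=\nu_k$ and $Y=Y_k$. The symbol $C(k,\ell)$ denotes a finite constant which does not depend on $N'$.

\subsection{The Fox Matrix}

For $y\in Y$, write $K_y=K_k\times Z_y$, where $Z_y$ is generated by the additional transpositions. Let $Z$ be the largest of the groups $Z_y$, let $p_y=|Z_y|^{-1}\sum_{\kappa\in Z_y}\kappa$, and let $I_y=\{r\le\bar\ell:y_r=y\}$. Define an $X_k\times Y$ matrix $J$ by
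$$J_{xy}=\sum_{r\in I_y}g_{x,r}\,p_y.$$
Its entries lie in the real group algebra of $Z*\F(\{g_{x,r}\})\subset\Gamma$.

\begin{lem}\label{lem_gap}
We have $\ell/(4\nu)\le JJ^*\le4\ell\nu$.
\end{lem}

\begin{proof}
We use the familiar splitting of a free generator into a creation and an annihilation part, as in \cite{AkOs}. On $\ell^2(Z*\F(\{g_{x,r}\}))$, let $f_{x,r}$ be the projection onto the reduced words beginning with $g_{x,r}$. These projections are mutually orthogonal. For a vector $\eta=(\eta_x)_{x\in X_k}$, we have $J^*\eta=\eta^++\eta^-$, where
$$\eta^+_y=p_y\sum_{x}\sum_{r\in I_y}g_{x,r}^{-1}(1-f_{x,r})\eta_x,\qquad\eta^-_y=p_y\sum_x\sum_{r\in I_y}g_{x,r}^{-1}f_{x,r}\eta_x.$$
The vector $g_{x,r}^{-1}(1-f_{x,r})\eta_x$ is supported on words beginning with $g_{x,r}^{-1}$. The $Z_y$-translates of all these vectors are thus orthogonal, and
$$\|\eta^+\|^2=\sum_x\sum_{r\le\bar\ell}|Z_{y_r}|^{-1}\|(1-f_{x,r})\eta_x\|^2 .$$
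This lies between $(\ell\nu-1)\|\eta\|^2$ and $\ell\nu\|\eta\|^2$. Each $\eta_y^-$ is a sum of $m\ell$ terms, so the Cauchy--Schwarz inequality gives $\|\eta^-\|^2\le m\ell\|\eta\|^2$. It remains to note that $\sqrt{\nu-1}-\sqrt m\ge1/(2\sqrt\nu)$ and $m\le\nu$, by \eqref{eq_nu}.
\end{proof}

Put $\Theta=4\ell\nu$ and $A=1-JJ^*/\Theta$, so that $\|A\|\le1-1/(16\nu^2)$. For an integer $j_0$ to be chosen below, let
\begin{equation}\label{eq_D}
D=\Theta^{-1}J^*\sum_{j<j_0}A^j.\qquad\text{Then}\quad JD=1-A^{j_0}\quad\text{and}\quad\|D\|\le P\ell^{-1/2}.
\end{equation}

\subsection{The Flow}

Let $H=\Gamma(X\setminus X_k)$. Then $M=\cN\rtimes H$, where $\cN$ is generated by the free Haar unitaries $axa^{-1}$, for $x\in X_k$ and $a\in H/K_k$. Write $x=e^{iS_x}$ with $S_x$ uniformly distributed on $[-\pi,\pi]$, and put $S_{x,a}=aS_xa^{-1}$. Let $\cS$ be the linear span of the $S_{x,a}$. For $f=\sum_af_aa\in\C H$, write $f\cdot\zeta=\sum_af_a\,a\zeta a^{-1}$. By \eqref{eq_Voic}, and because $K_k$ is finite,
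\begin{equation}\label{eq_S}
\|\zeta\|\le4\|\zeta\|_2,\qquad\|f\cdot\zeta\|_2\le\|f\|\,\|\zeta\|_2,\qquad(\zeta\in\cS).
\end{equation}
Let $S$ be the column $(S_x)_{x\in X_k}$, and put $\xi=D\cdot S$ and $E=A^{j_0}\cdot S$. We choose $j_0$, depending only on $k$ and $\ell$, so that $\|E_x\|\le1/\ell$ for all $x$. Each $\xi_y$ is self-adjoint, commutes with $K_y$, and has norm at most $P$.

Let $\mathcal A$ be the algebra generated by $H$ and the $S_x$. Its defining relations are those of $H$, together with $[S_x,K_k]=0$. So there is a derivation $\delta$ of $\mathcal A$ with $\delta(y)=i\xi_yy$ for $y\in Y$, which vanishes on $K$, on the $S_x$, and on the other letters of $H$. For $h\in H$ we have $\delta(h)=i\xi(h)h$, where $h\mapsto\xi(h)\in\cS$ is a cocycle. By \eqref{eq_D},
\begin{equation}\label{eq_w}
\xi(w_x)=\sum_yJ_{xy}\cdot\xi_y=S_x-E_x.
\end{equation}

The next lemma is the construction of \cite{OA}, adapted to our setting.

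\begin{lem}\label{lem_flow}
There is a one-parameter group $\alpha_t\in\mathrm{Aut}(M)$ with $\frac d{dt}\alpha_t(a)=\alpha_t(\delta(a))$ for $a\in\mathcal A$. It preserves $\cN h$ for each $h\in H$, and $L(\Gamma^j)$ for each $j\ge N'$.
\end{lem}

\begin{proof}
We first check that $\tau\circ\delta=0$. If $c$ is a monomial in the $S_{x,a}$ and $h\in H$, then $\delta(ch)\in\cN h$, so it suffices to take $h=e$. We have $\delta(S_{x,a})=i[\xi(a),S_{x,a}]$. Thus $\delta(c)$ is a finite linear combination of values of derivations which send one of the free variables $S_{x,a}$ to $i[S_{x',a'},S_{x,a}]$ and annihilate the others. Such a derivation generates the conjugation of $S_{x,a}$ by $e^{itS_{x',a'}}$, which preserves the joint distribution. Hence $\tau(\delta(c))=0$.

Write $\xi_y$ as $p_y\cdot$ applied to a real combination of terms $aS_xa^*$, where $a$ is a word in $Y^{\pm1}$, $Z$ and the $b_{x,r}^{\pm1}$. Substituting a tuple $u=(u_y)\in\prod_y(\cN y\cap K_y')$ for $Y$, and adjoints for inverses, gives a self-adjoint element $\xi_y(u)\in\cN\cap K_y'$. The polynomial differential equation
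\begin{equation}\label{eq_ODE}
\dot u_y=i\xi_y(u)u_y,\qquad u_y(0)=y,
\end{equation}
therefore has a unitary solution. This solution exists for all time, is real analytic, and lies in $L(\Gamma^{N'})$.

The substitution $y\mapsto u_y(t)$ defines $*$-homomorphisms $\alpha_t:\mathcal A\to M$ with $\frac d{dt}\alpha_t=\alpha_t\circ\delta$. The analytic function $t\mapsto\tau(\alpha_t(a))$ has all derivatives zero at $t=0$. So $\alpha_t$ preserves $\tau$ and extends to $M$. The group law follows from uniqueness in \eqref{eq_ODE}, and the invariance statements are then clear.
\end{proof}

Let $\beta$ be the automorphism of $\Gamma$ which sends $x$ to $xw_x$ for $x\in X_k$ and fixes $H$. We define
$$\theta=\alpha_{-1}\circ\beta.$$
Property (i) follows from Lemma \ref{lem_flow}.

\subsection{Proof of (ii)}

For $g\in\Gamma^N$, both $\theta(g)$ and $\iota(g)$ lie in $\cN\iota(g)$. Since $\iota$ is injective, these subspaces are mutually orthogonal. It is therefore enough to prove (ii) when $a=g$ is a group element.

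For $t\in[0,1]$, let $\beta_t:\Gamma^N\to U(M)$ be the homomorphism which sends $x\in X_k$ to $e^{itS_x}w_x$ and fixes the other generators. The path $\alpha_{-t}(\beta_t(g))$ joins $\iota(g)$ to $\theta(g)$. Its derivative is $\alpha_{-t}(\Xi_t(g)\beta_t(g))$, where $\Xi_t$ is a cocycle for $\mathrm{Ad}\circ\beta_t$. By \eqref{eq_w},
$$\Xi_t(y)=-i\xi_y\quad(y\in Y),\qquad\Xi_t(x)=ie^{itS_x}E_xe^{-itS_x}\quad(x\in X_k),$$
and $\Xi_t$ vanishes on the other generators. We expand $\Xi_t(g)$ using \eqref{eq_Fox}. A letter $x\in X_k$ contributes a term of norm at most $|g|_x/\ell$. Up to the factor $-i$, a letter $y\in Y$ contributes
$$\sum_{x\in X_k}\ \sum_{r=1}^{|g|_y}\pm\,c_r\big((\iota(h_r)D_{yx})\cdot S_x\big)c_r^*.$$
Here the $h_r\in\Gamma^N$ are distinct, and $c_r=\beta_t(h_r)\iota(h_r)^{-1}$ is a unitary in the algebra $\cN_0$ generated by the $S_{x,a}$ with $a\in\iota(\Gamma^N)$.

On the group generated by $\Gamma^N$ and the $g_{x,r}$, let $\chi$ be the total exponent of the $g_{x,r}$ with $r\le\bar\ell$. It vanishes on $\iota(\Gamma^N)$ and equals $-1$ on the support of $D_{yx}$. So the variables occurring in $(\iota(h_r)D_{yx})\cdot S_x$ are free from $\cN_0$. For $\zeta,\zeta'$ in the span of these variables and $c,c'\in\cN_0$, freeness gives
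$$\langle c\zeta c^*,c'\zeta'c'^*\rangle=\langle\zeta,\zeta'\rangle\,\langle c\otimes c^*,c'\otimes c'^*\rangle.$$
The inner sum above thus has the same $L^2$-norm as $\sum_r\pm((\iota(h_r)D_{yx})\cdot S_x)\otimes c_r\otimes c_r^*$. This vector is obtained from
$$\sum_r\pm\,\iota(h_r)\otimes c_r\otimes c_r^*\in\ell^2(H)\otimes L^2(M)\otimes L^2(M),$$
which has norm $|g|_y^{1/2}$, by applying the map $f\mapsto(fD_{yx})\cdot S_x$ to the first leg. That map has norm at most $2|K_k|^{1/2}\|D\|$. Using \eqref{eq_D} and the trivial bound $\|\theta(g)-\iota(g)\|_2\le2$, we get
$$\|\theta(g)-\iota(g)\|_2\le e^P\ell^{-1/2}\sum_{y\in Y}|g|_y^{1/2}+\min\Big(2,\ \ell^{-1}\sum_{x\in X_k}|g|_x\Big).$$
Since $\min(2,v)\le\sqrt{2v}$, this proves (ii).

\subsection{Proof of (iii)}

The words occurring in $\xi_y$ become longer as $\ell$ grows. The key estimate says that the derivative of $\xi_y$ nevertheless stays bounded.

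\begin{lem}\label{lem_Jacobian}
For $y,z\in Y$, we have $\|\partial_z\xi_y\|\le P$ and $\|\partial_s\xi_y\|\le C(k,\ell)$.
\end{lem}

\begin{proof}
The second bound follows from the triangle inequality. Indeed, as an expression in $Z$ and the $g_{x,r}$, the matrix $D$ depends only on $k$ and $\ell$, and $|b_{x,r}|_s=3$.

For the first bound, write $\partial=\partial_z$ and $\omega=\omega_z$. The map $\Delta(a)=a\otimes a^{-1}$ extends to an embedding of $L(H)$ in $\fM$. Hence $f\cdot T=\Delta(f)\#T$ has norm at most $\|f\|\|T\|$ for $T\in\fM$, and the same holds for matrices. For $f\in\C H$ and $\zeta\in\cS$, put
$$f'(\zeta)=\partial(f\cdot\zeta)-f\cdot\partial\zeta=\sum_af_a\big[(\partial a)a^{-1},\,a\zeta a^{-1}\big].$$
We claim that
\begin{equation}\label{eq_claim}
\|f'(\zeta)\|\le32\,\ell\,\|\zeta\|_2\qquad\text{for every entry $f$ of $J$ or $J^*$.}
\end{equation}
Fix $x$ and write $g_r=g_{x,r}$. Then $(\partial g_r)g_r^{-1}=\sum_{r'\in I_z,\,r'<r}\Delta(g_{r'})\#\omega$. For $f=J_{xy}$, this gives
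$$f'(\zeta)=\sum_{r'\in I_z}(1\otimes\eta_{r'}-\eta_{r'}\otimes1)\,\#\,\Delta(g_{r'})\,\#\,\omega,\qquad\eta_{r'}=\sum_{r\in I_y,\,r>r'}(g_rp_y)\cdot\zeta.$$
Haagerup's inequality and \eqref{eq_S} give $\|\eta_{r'}\|\le8\sqrt\ell\,\|\zeta\|_2$. Before the factor $\omega$, the term indexed by $r'$ lies in $(\cN\bar\otimes M^{op})(g_{r'}\otimes1)$. So \eqref{eq_claim} follows from Lemma \ref{lem_Haagerup} with $d=1$. For $f=J_{xy}^*$, we find
$$f'(\zeta)=-\Delta(p_y)\,\#\sum_{\substack{r\in I_y,\ r'\in I_z\\r'<r}}\Delta(g_r^{-1})\,\#\,(1\otimes\zeta-\zeta\otimes1)\,\#\,\Delta(g_{r'})\,\#\,\omega .$$
There are at most $\ell^2$ terms, each of norm at most $8\|\zeta\|_2$, and the elements $g_r^{-1}g_{r'}$ are distinct reduced words of length two. Lemma \ref{lem_Haagerup} with $d=2$ completes the proof of \eqref{eq_claim}.

Extend the notation $f'(\zeta)$ to matrices and columns. By \eqref{eq_claim} and Lemma \ref{lem_gap}, we have $\|A'(\zeta)\|\le P\ell\Theta^{-1/2}\|\zeta\|_2$. As $\partial S=0$, the Leibniz rule gives $\|\partial(A^j\cdot S)\|\le Pj\|A\|^{j-1}\ell\Theta^{-1/2}$. Consequently,
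$$\|\partial\xi\|\le\frac{P\ell}\Theta\sum_{j\ge0}\big(\|A\|^j+j\|A\|^{j-1}\big)\le P. \qedhere$$
\end{proof}

The elements $a\in M$ with $\partial_za\in\fM$ for all $z\in Y\cup\{s\}$ form a Banach $*$-algebra under the norm $\|a\|+\sum_z\|\partial_za\|$. We can solve \eqref{eq_ODE} locally in this algebra. For $y\in Y$, put $T_{yz}(t)=\partial_z\alpha_t(y)\,\alpha_t(y)^*$. The chain rule \eqref{eq_chain} also holds on $\mathcal A$, since $\alpha_t$ fixes the $S_x$ and $\partial_zS_x=0$. It gives
$$\dot T_{yz}=i[\alpha_t(\xi_y),T_{yz}]+i\sum_{y'\in Y}(\alpha_t\otimes\alpha_t)(\partial_{y'}\xi_y)\,\#\,T_{y'z}+i\delta_{z,s}(\alpha_t\otimes\alpha_t)(\partial_s\xi_y),$$
with $T_{yz}(0)=\delta_{y,z}\omega_y$. By Lemma \ref{lem_Jacobian} and Gronwall's inequality, the solution remains in the Banach algebra for all time. Moreover, for $|t|\le1$,
$$\|T_{yz}(t)\|\le e^P\quad(z\in Y),\qquad\|T_{ys}(t)\|\le C(k,\ell).$$

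For $x\in X_k$ we have $\theta(x)=x\,\alpha_{-1}(w_x)$. Also $\|\partial_sw_x\|\le3(\bar\ell+1)$, and Haagerup's inequality gives $\|\partial_yw_x\|\le\|\sum_{r\in I_y}g_{x,r}\|\le2\sqrt\ell$ for $y\in Y$. By \eqref{eq_chain}, for all $x\in X_k\cup Y$,
$$\|\partial_z\theta(x)\|\le e^P\sqrt\ell\quad(z\in Y),\qquad\|\partial_s\theta(x)\|\le C(k,\ell).$$
All other letters are fixed by $\theta$.

Let $a\in\C\Gamma^N$. Then $\partial_sa=0$ and $\sum_{x\in X_k\cup Y}\|\partial_xa\|_2\le e^P\cE_k(a)^{1/2}$. A further application of \eqref{eq_chain} yields
$$\|\partial_z\theta(a)\|_2^2\le e^P\ell\,\cE_k(a)\quad(z\in Y),\qquad\|\partial_s\theta(a)\|_2^2\le C(k,\ell)\,\cE_k(a).$$
For every other letter $z$ of level greater than $k$, it yields $\|\partial_z\theta(a)\|_2=\|\partial_za\|_2$. Therefore
$$\cE_{k+1}(\theta(a))\le\big(e^P\ell+2^{-N'}C(k,\ell)\big)\cE_k(a).$$
For $N'$ large, this is the required bound. It extends to $L(\Gamma^N)$ because $\cE_{k+1}$ is lower semicontinuous on $L^2(M)$. The bound for $\iota$ follows in the same way from the inequalities
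$$|\iota(g)|_y\le|g|_y+\ell\sum_{x\in X_k}|g|_x\quad(y\in Y),\qquad|\iota(g)|_s\le3(\bar\ell+1)\sum_{x\in X_k}|g|_x,$$
and $|\iota(g)|_z\le|g|_z$ for the remaining letters. This finishes the proof of Proposition \ref{prop_step}.

\section{Proof of Theorem \ref{thm_main}}\label{sec_proof}

\subsection{The Group $G$}

Put $\Lambda_2=1$ and $N_2=2+R_2$. Given $\Lambda_k$ and $N_k$, let
$$\ell_k=4^kB_k\Lambda_k,\qquad\Lambda_{k+1}=B_k\ell_k\Lambda_k.$$
Apply Proposition \ref{prop_step} with $\ell=\ell_k$ and $N=N_k$, taking $N_{k+1}=N'\ge k+1+R_{k+1}$. Denote the resulting maps by $\iota_k$ and $\theta_k$, and write $\Gamma_k=\Gamma^{N_k}$. Since $\log\Lambda_{k+1}\le2\log\Lambda_k+P$, we have
\begin{equation}\label{eq_h0}
h_0:=\sup_k2^{1-k}\log\Lambda_k<\infty.
\end{equation}

Let $G_k=\Gamma(X_k\cup\cdots\cup X_{N_k})$. Then $\iota_k$ embeds $G_k$ in $G_{k+1}$, and we define
$$G=\varinjlim(G_k,\iota_k).$$
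We have $\Gamma_k=\Gamma(\bigcup_{j<k}X_j)*_KG_k$, and $\iota_k$ is the identity on the first factor. Hence
$$\varinjlim(\Gamma_k,\iota_k)=\Gamma*_KG.$$
Let $\sigma_k:L(\Gamma_k)\to L(\Gamma*_KG)$ be the canonical embeddings, so that $\sigma_{k+1}\iota_k=\sigma_k$.

The group $G$ contains $\F_2$. It is locally virtually free because $K$ is locally finite. It is ICC because $K$ is ICC, and the centralizer in $K$ of an element of $G_k\setminus K$ fixes a point of $\Omega(X)$, hence is finite.

\subsection{The Isomorphism}

We use an approximate intertwining argument in the style of Elliott \cite{El}.

\begin{prop}\label{prop_iso}
We have $L(\Gamma)\cong L(\Gamma*_KG)$.
\end{prop}

\begin{proof}
Put $\vartheta_k=\theta_{k-1}\circ\cdots\circ\theta_2\in\mathrm{Aut}(M)$. By Proposition \ref{prop_step}(i), $\vartheta_k(L(\Gamma_k))=L(\Gamma_k)$. Suppose that $b\in L(\Gamma_j)$ satisfies $\cE_j(b)\le c\Lambda_j$, and let $a=\vartheta_j^{-1}(b)$. By (iii), $\cE_k(\vartheta_k(a))\le c\Lambda_k$ for all $k\ge j$. Then (ii) gives
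\begin{equation}\label{eq_Cauchy}
\|\sigma_{k+1}\vartheta_{k+1}(a)-\sigma_k\vartheta_k(a)\|_2=\|(\theta_k-\iota_k)(\vartheta_k(a))\|_2\le c^{1/2}2^{-k}.
\end{equation}
The elements of finite energy are $\|\cdot\|_2$-dense in $L(\Gamma_j)$, and the maps $\sigma_k\vartheta_k$ are isometric. So $\Phi(a)=\lim_k\sigma_k\vartheta_k(a)$ exists in $\|\cdot\|_2$ for all $a\in\bigcup_jL(\Gamma_j)$. The map $\Phi$ is a trace-preserving $*$-homomorphism, and it extends to an embedding of $M$.

Let $g\in\Gamma_i$, and let $g_j\in\Gamma_j$ be its image under $\iota_{j-1}\circ\cdots\circ\iota_i$. By (iii), $\cE_j(g_j)\le c\Lambda_j$, with $c$ independent of $j$. Summing \eqref{eq_Cauchy} over $k\ge j$, we get
$$\|\Phi(\vartheta_j^{-1}(g_j))-\sigma_i(g)\|_2\le c^{1/2}2^{1-j}.$$
So the image of $\Phi$ contains every element of $\Gamma*_KG$, and $\Phi$ is onto.
\end{proof}

Let $\mathcal R=L(K)$, which is the hyperfinite II$_1$ factor. For each letter $x$, replace $x$ by a semicircular generator of $W^*(x)$, and cut it by the minimal projections $p$ of $L(K_x)$. This shows that $L(\Gamma)$ is generated by $\mathcal R$ and elements $p\,s_{x,p}\,p$, where $(s_{x,p})$ is a free semicircular family, free from $\mathcal R$. The trace of each $p$ is a power of $1/2$.

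If $\tau(p)=2^{-a}$, then cutting by matrix units of $\mathcal R$ exchanges one free semicircular element for $4^a$ free semicircular elements compressed by $p$ \cite{Dy}. Infinitely many free semicircular elements thus absorb all the $p\,s_{x,p}\,p$. In other words, $L(\Gamma)*L(\F_\infty)\cong\mathcal R*L(\F_\infty)$ by an isomorphism which fixes $\mathcal R$. Also $\mathcal R*L(\F_\infty)\cong L(\F_\infty)$ \cite{Dy}. Proposition \ref{prop_iso} now gives
\begin{align*}
L(\F_\infty)\cong L(\Gamma)*L(\F_\infty)&\cong L(G)*_{\mathcal R}\big(L(\Gamma)*L(\F_\infty)\big)\\
&\cong L(G)*_{\mathcal R}\big(\mathcal R*L(\F_\infty)\big)=L(G)*L(\F_\infty).
\end{align*}

\subsection{The Entropy Estimate}

The following proposition completes the proof of Theorem \ref{thm_main}. Its proof rests on the fact that a word of length $\Lambda$ hardly changes under free perturbations of its letters of size much smaller than $\Lambda^{-1/2}$.

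\begin{prop}
We have $h(L(G))\le h_0$.
\end{prop}

\begin{proof}
Fix a finite set $F\subset G$ and $\epsilon\in(0,1)$. By Proposition \ref{prop_step}(iii), there is $c\ge1$ such that for all large $k$ we have $F\subset G_k$ and $\cE_k(g)\le c\Lambda_k$ for $g\in F$. Fix such a $k$. Below, $x$ runs over the finitely many letters of $G_k$. Choose a finite subgroup $K'\subset K$, containing every $K_x$, so that $F$ lies in the group $G'$ generated by $K'$ and these letters. Put
$$\eta_x^2=\frac{\epsilon^2}{4c\Lambda_k2^{\lev x}|K_x|},\qquad\text{so that}\quad\sum_x\eta_x^2|g|_x\le\frac{\epsilon^2}4\quad(g\in F).$$

Let $\rho_n:K'\to U(n)$ be a multiple of the regular representation plus fewer than $|K'|$ copies of the trivial one. The commutant $\mathcal W_x$ of $\rho_n(K_x)$ has dimension $d_x=n^2/|K_x|+O(n)$. For $z\in\prod_x\mathcal W_x$ and $g\in G'$, define $g(z)$ from the normal form of $g$ by substituting $\rho_n(\kappa)$ for $\kappa$, $z_x$ for $x$, and $z_x^*$ for $x^{-1}$. Approximate representations of a finite group are close to exact ones. So a sufficiently good microstate for $G$ is within $\epsilon$, for $d_F$, of a representation $g\mapsto g(u)$, where $u\in\prod_xU(\mathcal W_x)$ is as good a microstate for $G'$ as we wish.

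Let $C_x$ be independent complex Gaussian matrices with entries of variance $1/n$. Put
$$V_x=|K_x|^{-1/2}\sum_{\kappa\in K_x}\rho_n(\kappa)C_x\rho_n(\kappa)^*\in\mathcal W_x.$$
As $n\to\infty$ and the distribution of $(\rho_n,u)$ tends to that of the generators of $G'$, the $C_x$ converge in probability to a circular family which is $*$-free from $L(G')$ \cite{Vo}. In the limit, the distinct $K'$-conjugates of the $V_x$ form a circular family which is $*$-free from the $K'$-conjugates of the letters. Since normal forms are reduced, the monomials obtained by expanding $g(u+\eta V)$ are orthonormal in the limit. Hence, for $g\in F$,
$$\|g(u+\eta V)-g(u)\|_2^2\longrightarrow\prod_x(1+\eta_x^2)^{|g|_x}-1\le e^{\epsilon^2/4}-1<\epsilon^2 .$$
Consider the set
$$\mathcal B_u=\Big\{z\in\prod_x\mathcal W_x:\ \|z_x\|_2\le3\text{ for all }x,\ \ \|g(z)-g(u)\|_2<\epsilon\text{ for all }g\in F\Big\}.$$
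For all sufficiently good $u$ and all large $n$, it contains $u+\eta V$ with probability at least $1/2$.

We measure volumes using the unnormalized Hilbert--Schmidt norm. The maximum of the Gaussian density shows that $\mathrm{vol}(\mathcal B_u)\ge\frac12\prod_x(\pi\eta_x^2|K_x|/n)^{d_x}$. The ball $\|z_x\|_2\le3$ in $\mathcal W_x$ has volume at most $(9\pi en/d_x)^{d_x}$. The sets $\mathcal B_u$ and $\mathcal B_{u'}$ are disjoint if $\|g(u)-g(u')\|_2\ge2\epsilon$ for some $g\in F$. For suitable $(F',\gamma)$ and large $n$, it follows that
$$\mathrm{Cov}_n(F,6\epsilon;F',\gamma)\le2\prod_x(25/\eta_x^2)^{d_x}.$$
Using \eqref{eq_dim}, we conclude that
$$\limsup_nn^{-2}\log\mathrm{Cov}_n(F,6\epsilon;F',\gamma)\le2^{1-k}\log\Lambda_k+\sum_{i\ge k}2^{-i}\log\big(100c\,\epsilon^{-2}2^i|K_i|\big).$$
The first term is at most $h_0$ by \eqref{eq_h0}, and the second tends to $0$ as $k\to\infty$.
\end{proof}

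\section{Applications to Free Products and Free Unitary Quantum Groups}\label{sec_apps}

\subsection{Proof of Corollary \ref{cor_main}}

Put $Q=L(G)$. Theorem \ref{thm_main} and \eqref{eq_DR} give
$$Q^t*L(\F_\infty)\cong L(\F_\infty)^t\cong L(\F_\infty),\qquad(t>0),$$
the last isomorphism being due to R\u adulescu \cite{Ra}. By \eqref{eq_absorb} and Theorem \ref{thm_OA}, $Q*L(\Z)\cong L(\F_2)$. In the same way, any countable free product of at least two amplifications of $Q$ absorbs one copy of $L(\F_\infty)$ for each of its components, and so is isomorphic to $L(\F_2)$.

A non-amenable subalgebra of a free group factor has positive $1$-bounded entropy. This is the solution of the Peterson--Thom conjecture, in the form obtained from \cite{Hay2} together with \cite{BeCa} or \cite{BoCo}. Thus $0<h(Q)<\infty$. Since $h(Q^t)=t^{-2}h(Q)$ \cite{HJK}, the factors $Q^t$ are pairwise non-isomorphic. \qed

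\subsection{The Free Unitary Quantum Groups}

Let $n\ge3$, and let $v_{rs}$ be the generators of $L^\infty(O_n^+)$. Let $\cQ_n$ be the von Neumann algebra generated by the products $v_{rs}v_{r's'}$. It is the von Neumann algebra of the quantum automorphism group of $M_n(\C)$ \cite{Ba2}. It is a non-amenable II$_1$ factor \cite{Br3} and is strongly $1$-bounded \cite{BEHY}.

\begin{prop}\label{prop_Un}
We have $L^\infty(U_n^+)\cong\cQ_n*L(\Z)$. This algebra is a free group factor if and only if $\cQ_n$ is a free factor of $L(\F_2)$.
\end{prop}

\begin{proof}
By \cite{Ba}, $L^\infty(U_n^+)$ is generated by the elements $zv_{rs}$, where $z$ is a Haar unitary which is $*$-free from $L^\infty(O_n^+)$. The automorphism $v_{rs}\mapsto-v_{rs}$ grades $L^\infty(O_n^+)$, with even part $\cQ_n$. Polar decomposition gives a non-zero odd partial isometry. Since $\cQ_n$ is a II$_1$ factor, we can patch together translates of a piece of it to obtain an odd unitary $w$.

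Now $v_{rs}\in w\cQ_n$ and $zw=\sum_r(zv_{r1})(v_{r1}w)$. So the $zv_{rs}$ generate the same algebra as $\cQ_n$ and $zw$. The unitary $zw$ is Haar and $*$-free from $\cQ_n$, which proves the first statement. Together with Theorem \ref{thm_OA}, it also proves one implication of the second.

Conversely, suppose that $\cQ_n*Q'\cong L(\F_2)$. Taking infinitely many copies, we get
$$L(\F_\infty)\cong(\cQ_n*Q')^{*\infty}\cong\cQ_n*(\cQ_n*Q')^{*\infty}\cong\cQ_n*L(\F_\infty).$$
By \eqref{eq_absorb}, the last algebra is isomorphic to $\cQ_n*L(\Z)$.
\end{proof}

\begin{rem}
By Proposition \ref{prop_Un}, Brannan's question asks whether $\cQ_n$ behaves like the factor $L(G)$ of Theorem \ref{thm_main}. A negative answer would require an obstruction finer than strong $1$-boundedness. Our construction does not give a positive answer either. We choose each length $\ell_k$ after the losses $B_k$ are known, and the fixed quadratic relations of $O_n^+$ leave no such freedom.
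\end{rem}

\end{document}
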